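\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ba}{\mathbb{A}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\bn}{\mathbb{N}}
\newcommand{\bz}{\mathbb{Z}}
\DeclareMathOperator{\ara}{ara}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\length}{length}

\title[Toric surfaces as set-theoretic complete intersections]{Toric surfaces of codimension at least four are set-theoretic complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
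\keywords{Set-theoretic complete intersection; arithmetic rank; toric ideal; projective monomial curve.}

\begin{document}

\begin{abstract}
It is a long-standing question whether, in characteristic zero, the ideal of a projective monomial curve is generated up to radical by as many polynomials as its height. Over an algebraically closed field, we prove that it is whenever the height is at least four. The same holds for every two-dimensional toric ideal, and for the ideal of every projective curve of geometric genus at most one with only unibranch singularities. The polynomials are not required to be homogeneous. These results follow from a theorem valid in any dimension $d$: in affine $n$-space, $n\geq 2d+2$, the image of a suitable set-theoretic complete intersection under a finite bijective map is again a set-theoretic complete intersection. The Frobenius map of positive characteristic is replaced by one universal pair of equations, built from roots of unity in a Laurent ring and contracted back to a polynomial ring.
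\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero and set $A=k[x_1,\ldots,x_n]$. Given vectors $\underline{a}=a_1,\ldots,a_n\in\bz^2$ spanning a group of rank two, let $\fp_{\underline{a}}$ be the kernel of
\[
A\longrightarrow k[t_1^{\pm1},t_2^{\pm1}],\qquad x_i\mapsto t^{a_i}.
\]
This is a binomial prime of height $n-2$, and its zero set is an affine \emph{toric surface}. If $a_i=(\delta_i,\delta-\delta_i)$ with $0=\delta_1<\cdots<\delta_n=\delta$, it is the ideal of a \emph{monomial curve} in $\bp^{n-1}$. The \emph{arithmetic rank} $\ara(I)$ of an ideal $I$ is the least number of polynomials generating an ideal with the same radical as $I$. When it equals the height, $I$ and its affine zero set are called \emph{set-theoretic complete intersections}.

Our goal is to prove that
\[
\ara(\fp_{\underline{a}})=n-2\qquad\text{for all }\underline{a}\text{ and all }n\geq 6 .
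\]
In particular, the ideal of every monomial curve in $\bp^5,\bp^6,\ldots$ is a set-theoretic complete intersection. So is that of every smooth rational or elliptic curve in these spaces (Theorem~\ref{main}). No Cohen-Macaulay hypothesis is made.

Behind this lies a general statement. Call a variety \emph{primitive} if, in some embedding and near itself, it is cut out by as many equations as its codimension, all but one of them having generically independent gradients (Definition~\ref{defprim}). Complete intersections are primitive. We show that finite bijective images of primitive varieties are primitive, and that a primitive variety of dimension $d$ is a set-theoretic complete intersection in every embedding in $\ba^n$ with $n\geq 2d+2$ (Theorem~\ref{general}).

There are two limitations. The method does not reach surfaces in $\ba^4$ or $\ba^5$. Also, our equations are not homogeneous. For a projective curve they cut out the affine cone, and do not present the curve as an intersection of projective hypersurfaces.

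Let us recall earlier work. In positive characteristic, projective monomial curves are set-theoretic complete intersections by Moh \cite{moh}, following Hartshorne \cite{har} and Ferrand \cite{fer}. Barile, Morales and Thoma extended this to simplicial toric varieties with full parametrization, and showed that one extra equation suffices in characteristic zero \cite{bmt1}. They also proved that, in characteristic zero, binomials attain the height only for complete intersections \cite{bmt2}. Affirmative answers in characteristic zero, with homogeneous equations, are known for special families. These include the arithmetically Cohen-Macaulay monomial curves in $\bp^3$ \cite{rv1}, the rational normal curves \cite{rv2}, and the families of Thoma \cite{tho} and \c{S}ahin \cite{sah}. See \cite{dc} and \cite{wz} for surveys.

The arguments in characteristic $p$, like that of Cowsik and Nori \cite{cn}, rest on the fact that a high $p$-th power of an equation written over a bijective cover descends to the base. Our replacement for this resembles the scheme by which O'Carroll and Planas-Vilanova \cite{op}, using the Eisenbud-Sturmfels theory \cite{es}, decompose positive critical binomial ideals. They invert variables, make a unimodular monomial change of coordinates that exhibits the ideal as a complete intersection, and contract back. The coordinate hyperplanes cause little trouble because there the equations become pure powers.

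We take similar steps for a single auxiliary variety of codimension two. Its two natural equations in the Laurent ring do not contract well, so we first replace them by a multiple structure whose equations do. That structure is a deformation of a union of components of the binomial ideal $(s^\kappa-z^\kappa)$; compare \cite[Section~7]{op}.

Section~\ref{first} introduces primitive systems. Sections~\ref{deforming} and \ref{contracting} construct the universal pair of equations, which Section~\ref{elimination} uses to eliminate one variable together with one equation. Section~\ref{surfaces} supplies the surfaces from which the elimination starts. The last section assembles the proof and gives examples.

Throughout, a variety is an irreducible closed subset $Z$ of an affine space over $k$, with ideal $I(Z)$ and function field $k(Z)$. If $Z\subset\ba^n$ is understood and $u\in I(Z)$, then $\nabla u\in k(Z)^n$ denotes the gradient of $u$ along $Z$. The set $\bn$ contains $0$.

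\section{First properties of primitive systems}\label{first}

\begin{definition}\label{defprim}
Let $Z\subset\ba^n$ be a variety of codimension $m\geq1$. A sequence $\underline{u}=u_1,\ldots,u_m$ in $A$ \emph{isolates} $Z$ if $Z$ is a connected component of $V(\underline{u})$. We then write $J(\underline{u})$ for the $I(Z)$-primary component of $(\underline{u})$. By the Unmixedness Theorem, it agrees with $(\underline{u})$ locally at every point of $Z$. If moreover $\nabla u_1,\ldots,\nabla u_{m-1}$ are linearly independent, $\underline{u}$ is a \emph{primitive system} for $Z$. A variety, or its coordinate ring, is \emph{primitive} if it has a primitive system in some embedding.
\end{definition}

The name comes from the primitive multiple structures of B\u{a}nic\u{a} and Forster \cite{bf}, although we impose the condition only generically.

\begin{lemma}\label{basic}
Let $Z\subset\ba^n$ be a variety of dimension $d$ and codimension $m$.
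\begin{itemize}
\item[$(a)$] A primitive system $\underline{u}$ remains primitive, with the same $J=J(\underline{u})$, if elements of $J^2$ are added to its terms.
\item[$(b)$] Suppose that $\underline{u}$ isolates $Z$, that its gradients span a space of dimension at least $m-1$, and that $\nabla u_1,\ldots,\nabla u_j$ are independent, $j<m$. Then $\underline{u}$ becomes primitive after reordering $u_{j+1},\ldots,u_m$.
\item[$(c)$] If $Z$ is primitive, then $Z\times0\subset\ba^{n+N}$ has a primitive system for some $N$. Non-empty principal open subsets of $Z$ are primitive too.
\item[$(d)$] If $Z\subset\ba^n$ has a primitive system and $n\geq2d+2$, then $\ara(I(Z))=m$.
\end{itemize}
\end{lemma}
\begin{proof}
Part $(a)$ follows from Nakayama's Lemma, and $(b)$ is linear algebra.

Adjoining a new coordinate $y=h$, with $h$ a polynomial, preserves the existence of a primitive system: put $y-h$ in front. Suppose that $Z$ has a primitive system in an embedding with coordinates $y_1,\ldots,y_N$, and adjoin $x_1,\ldots,x_n$ in this way. On $Z$ we have $y_i=h_i(x)$ for some polynomials $h_i$. Replacing $y_i$ by $y_i-h_i(x)$ gives the first claim of $(c)$. For the open set $h\neq0$, put $yh-1$ in front.

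For $(d)$, write $\mu$ for the minimal number of generators. Mohan Kumar \cite[Theorem~5]{mk} proved that an ideal $J$ of $A$ with $\mu(J/J^2)\geq\dim A/J+2$ satisfies $\mu(J)=\mu(J/J^2)$. For $J=J(\underline{u})$ we have $\mu(J/J^2)=m\geq d+2$.
\end{proof}

\section{Deforming a binary form whose roots are roots of unity}\label{deforming}

In this section and the next, fix an integer $p\geq2$, and set $\rho=p+1$ and $\Pi=s^p-t$.

\begin{lemma}\label{roots}
There are distinct roots of unity $\omega_1,\ldots,\omega_\rho\in k$ with the following property. Set $\varphi=\prod_i(s-\omega_i)$. For each $0\leq h\leq\rho$, every function $\{\omega_1,\ldots,\omega_\rho\}\to k$ has the form $P+Q/\varphi'$, where $P,Q\in k[s]$, $\deg P<h$ and $\deg Q<\rho-h$.
\end{lemma}
\begin{proof}
For $1\leq h\leq\rho$, the Hankel determinant $H_h=\det(\sum_i\omega_i^{\alpha+\beta})_{0\leq\alpha,\beta<h}$ is a polynomial in the $\omega_i$ with integer coefficients. It is non-zero, being positive at distinct real numbers. Since $k$ has infinitely many roots of unity, we can choose the $\omega_i$ among them with all $H_h\neq0$. They are distinct because $H_\rho$ is their discriminant.

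The bilinear form $\sum_i f(\omega_i)g(\omega_i)$ is then non-degenerate on the $h$-dimensional space of the functions $P$. The $(\rho-h)$-dimensional space of the functions $Q/\varphi'$ is orthogonal to it, since $\sum_i\omega_i^j/\varphi'(\omega_i)=0$ for $0\leq j\leq\rho-2$. Hence the two spaces are complementary.
\end{proof}

\begin{notation}\label{not}
Fix such $\omega_i$ and an even $\kappa\geq2$ with $\omega_i^\kappa=1$ for all $i$. Set $M=\kappa p$, $r=\kappa\rho$ and
\[
\Phi=\prod_i(s-\omega_iz)=s\Phi_1-\varepsilon z^\rho ,
\]
where $\Phi_1$ is a form of degree $p$ and $\varepsilon^\kappa=1$. Since $\Phi_1(\omega_i,1)=\varepsilon/\omega_i$, there is a form $v_0$ with
\begin{equation}\label{base}
\Phi_1^\kappa+\Phi v_0=z^M .
\end{equation}
Set $\Lambda=\kappa\Phi_1^{\kappa-1}+sv_0$. Differentiate \eqref{base} with respect to $s$ at $(\omega_i,1)$ and use $\Phi'=\Phi_1+s\Phi_1'$. This gives
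\begin{equation}\label{lambda}
\Lambda(\omega_i,1)=\kappa/\varphi'(\omega_i).
\end{equation}
A polynomial in $s,z$ has \emph{size at most} $e$ if it involves only monomials $s^iz^j$ with $2i+j\leq e$.
\end{notation}

\begin{lemma}\label{linear}
Let $l\in\bz$. Every form of degree $M+l$ in $k[s,z]$ can be written as
\[
\Lambda\alpha+\Phi_1^\kappa\beta+\Phi\gamma-\delta,
\]
with forms $\alpha,\beta,\gamma,\delta$ of degrees $p+l$, $l$, $M-\rho+l$, $M+l$, where $z$ divides $\alpha$ and $\beta$, the size of $\alpha$ is at most $2p$, the size of $\delta$ is at most $M$, and $\deg_s\delta\leq p$. (Forms of negative degree are zero.)
\end{lemma}
\begin{proof}
If $M+l<p$, the given form has size at most $2p\leq M$, and $\delta$ alone suffices. Otherwise, it is enough to match its values at the points $(\omega_i,1)$, for then the difference is a multiple of $\Phi$. By \eqref{base} and \eqref{lambda}, the displayed expression takes at these points the values of $\kappa\alpha/\varphi'+\beta-\delta$.

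If $l\geq1$, then $\beta(s,1)$ may be any polynomial of degree less than $l$, and $\alpha(s,1)$ any polynomial of degree less than $\rho-l$. If $l\leq0$, then $\delta(s,1)$ may be any polynomial of degree less than $\min(\rho,1-l)$, and $\alpha(s,1)$ any polynomial of degree less than $\rho-(1-l)$. Lemma~\ref{roots} applies in both cases.
\end{proof}

The essential feature of the next result is that $U$ is arbitrary, while the expressions in $(b)$ do not depend on it.

\begin{proposition}\label{formal}
Let $D$ be a $k$-algebra and $U\in1+sD[[s]]$. There exist $f,g\in D[[t]][s,z]$ and $v\in D[[t,s,z]]$ such that:
\begin{itemize}
\item[$(a)$] $f$ has size at most $2\rho$, $g$ has size at most $M$, and $g\equiv z^M$ modulo $t$;
\item[$(b)$] modulo $z$, we have $f\equiv s\Pi$, $g\equiv(-t)^{\kappa-1}\Pi$ and $v\equiv(-ts)^{\kappa-1}$;
\item[$(c)$] $s^\kappa g-fv\equiv z^rU$ modulo $z^{r+1}$.
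\end{itemize}
\end{proposition}
\begin{proof}
Give $s$ and $z$ weight $1$, and $t$ weight $\rho$. We solve the equation
\[
\mathcal{E}:=f_1^\kappa(U+w)+(sf_1-\varepsilon z^\rho)v_1-g=0
\]
by successive approximation, starting from $(f_1,w,v_1,g)=(\Phi_1-t,0,v_0,z^M)$. By \eqref{base}, all the terms of $\mathcal{E}$ then have weight greater than $M$.

Suppose that the lowest part of $\mathcal{E}$ has weight $M+h$, $h\geq1$. Write it as $\sum_it^i\mathcal{E}_i$, with $\mathcal{E}_i\in D[s,z]$ a form of degree $M+h-i\rho$. Lemma~\ref{linear}, extended $D$-linearly, expresses $\mathcal{E}_i$ through forms $\alpha_i,\beta_i,\gamma_i,\delta_i$. Subtract $\sum_it^i(\alpha_i,\beta_i,\gamma_i,\delta_i)$ from $(f_1,w,v_1,g)$. The four corrections have weights $p+h$, $h$, $M-\rho+h$ and $M+h$. Hence, up to terms of higher weight, $\mathcal{E}$ decreases by
\[
\sum_it^i(\Lambda\alpha_i+\Phi_1^\kappa\beta_i+\Phi\gamma_i-\delta_i),
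\]
which is its lowest part. So the process converges to a solution.

In this solution, $f_1$ has size at most $2p$, and $f_1\equiv\Pi$ and $w\equiv0$ modulo $z$. Also $g$ has size at most $M$ and $\deg_sg\leq p$. A monomial in $s,z$ of size at most $M$ has weight at most $M$, so all the corrections made to $g$ are divisible by $t$. Thus $f=sf_1-\varepsilon z^\rho$ and $g$ satisfy $(a)$, and $f\equiv s\Pi$ modulo $z$. Since $(sf_1)^\kappa\equiv z^r$ modulo $f$, multiplying $\mathcal{E}=0$ by $s^\kappa$ gives $s^\kappa g-fv=z^r(U+w)$ for some $v$. This is $(c)$.

Setting $z=0$ in $\mathcal{E}=0$ shows that $g|_{z=0}-(-t)^{\kappa-1}\Pi=s\Pi\,Q$ with $Q\in D[[t,s]]$. If $Q\neq0$, the coefficient of the lowest power of $t$ on the right is a non-zero multiple of $s^{p+1}$. The left side has degree at most $p$ in $s$, so $Q=0$. Finally, set $z=0$ in $(c)$ and cancel the non-zero-divisor $s\Pi$ to obtain the assertion on $v$.
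\end{proof}

\section{Contracting from the Laurent ring}\label{contracting}

Fix also $a\geq1$, and set $q=2ap+1$ and $P=k[t,y,c_0,\ldots,c_{p-1}]$. With $E=c_0+c_1s+\cdots+c_{p-1}s^{p-1}$, let
\[
W=\{(s^p,s^q,c_0,\ldots,c_{p-1})\mid E=0\}\subset\Spec P=\ba^{p+2}.
\]
This is a variety of dimension $p$, with normalization $\Spec k[s,c_1,\ldots,c_{p-1}]$. In $P_t$ we make the unimodular monomial change of variables $s=yt^{-2a}$. Then
\[
P_t=k[t^{\pm1},s,c_0,\ldots,c_{p-1}]\quad\text{and}\quad I(W)P_t=(\Pi,E).
\]

\begin{theorem}\label{universal}
There exist $F,G\in P$ that isolate $W$ and such that, at each point of $W$ with $t\neq0$, the differential of $F$ is a non-zero multiple of that of $\Pi$.
\end{theorem}
\begin{proof}
We first fix some constants. Set $e=2r+1$ and $Q=k[t,s,c_0,\ldots,c_{p-1},\zeta]$, with $\zeta$ a new variable. Let $\theta:Q\to P_t$ send $\zeta$ to $t^{-a}$ and fix the other variables. Call an element of $Q$ \emph{short} if its degree in $s$ is less than $ep$ and its degree in $\zeta$ is at most $2r$. For $\ell_0=2aep+2ar+1$ we have
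\begin{equation}\label{short}
\theta(t^{\ell_0}\alpha)\in tP\quad\text{for every short }\alpha .
\end{equation}
Set $\ell=\ell_0+\kappa+e$, $\fb=(t^\ell,\Pi^e)$ and $b=p(\ell+e)$. Then $s^b\in\fb$.

Apply Proposition~\ref{formal} to the polynomial ring $D=k[\lambda,\gamma_1,\ldots,\gamma_{p-1}]$ and the binomial series
\[
U=(1+\gamma_1s+\cdots+\gamma_{p-1}s^{p-1})^\lambda .
\]
Delete from $f$ and $g$ the terms divisible by $t^\ell$. Delete from $U$ and $v$ those divisible by $t^\ell$, $s^b$ or $z^{r+1}$. The resulting polynomials still satisfy $(a)$ and $(b)$ of that proposition, and for some $w\in D[t,s,z]$,
\begin{equation}\label{trunc}
s^\kappa g-fv\equiv z^rU+z^{r+1}w\pmod{\fb D[t,s,z]}.
\end{equation}
Let $\delta$ bound the degrees of $f,g,v,w$ in the $\gamma_i$. Choose an even $N\geq2(\delta+b)$ and set $\nu=Nr$. Denote by $*$ the substitution
\[
\lambda\mapsto\nu,\qquad\gamma_i\mapsto c_i/c_0,\qquad z\mapsto\zeta c_0^N .
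\]

The terms of $f,g,v$ that are free of $z$ do not involve the $\gamma_i$. A term of $f$, $g$, $v$ or $z^{r+1}w$ containing $z^j$, $j\geq1$, becomes a multiple of $c_0^{Nj-\delta}$. Hence $f^*,g^*,v^*$ and $(z^{r+1}w)^*$ lie in $Q$. Since $c_0\equiv E$ modulo $s$, the binomial theorem gives
\[
c_0^{Nj-\delta}\in(E^{Nj-N/2},s^b).
\]
Moreover $(z^rU)^*\equiv\zeta^rE^\nu$ modulo $\fb Q_{c_0}$, and $c_0$ is a non-zero-divisor modulo $\fb Q$. So Proposition~\ref{formal}$(b)$ and \eqref{trunc} yield, in $Q$,
\begin{align*}
f^*&\equiv s\Pi &&\pmod{(E^{N/2},\Pi^e,t^\ell)},\\
s^\kappa g^*-f^*v^*&\equiv\zeta^rE^\nu &&\pmod{(E^{\nu+1},\Pi^e,t^\ell)}.
\end{align*}

Next we remove $t^\ell$ from these congruences. Each of $f^*,g^*,v^*$ has degree at most $r$ in $\zeta$, and the generators of the two ideals do not involve $\zeta$. So the coefficient of $t^\ell$ can be taken of degree in $\zeta$ at most $r$ in the first congruence, and at most $2r$ in the second. It can also be reduced modulo $\Pi^e$, which is monic in $s$. Thus there is a short $\alpha$, with $\deg_\zeta\alpha\leq r$, such that $f'=f^*-t^\ell\alpha$ satisfies
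\begin{equation}\label{fprime}
f'\equiv s\Pi\pmod{(E^{N/2},\Pi^e)}.
\end{equation}
The second congruence still holds with $f'$ in place of $f^*$. Since $t^{\kappa+e}=(s^p-\Pi)^{\kappa+e}$ lies in $(s^\kappa,\Pi^e)$, there is likewise a short $\beta$ such that $g'=g^*-t^{\ell_0}\beta$ satisfies
\begin{equation}\label{gprime}
s^\kappa g'-f'v^*\equiv\zeta^rE^\nu\pmod{(E^{\nu+1},\Pi^e)}.
\end{equation}

Define $F=t^{2a\rho}\theta(f')$ and $G=t^{aM}\theta(g')$. We have $\theta(s^i\zeta^j)=y^it^{-a(2i+j)}$. Therefore \eqref{short} and Proposition~\ref{formal}$(a)$, $(b)$ show that $F,G\in P$, and that
\begin{equation}\label{pure}
G\equiv c_0^{NM}\pmod{tP},\qquad F\equiv y^\rho\pmod{(t,c_0)P}.
\end{equation}

Consider the local ring of $\ba^{p+2}$ at a point of $W$ with $t\neq0$. There $s$ is a unit. By \eqref{fprime}, $F$ is a unit multiple of $\Pi$ plus a multiple of $E^{N/2}$. As $N/2\geq2$, this proves the assertion on differentials. It also gives $(F,E)=(\Pi,E)$ and $\Pi^e\in(F,E^{\nu+1})$. Then \eqref{gprime} shows that $(F,G)=(F,E^\nu)$ in this local ring. So $W$ is a component of $V(F,G)$ of multiplicity $\nu$, and no other component meets it where $t\neq0$.

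It remains to show that no other component meets the hyperplane $t=0$. By \eqref{pure}, $V(F,G,t)$ is the linear space $L=V(t,y,c_0)$, of dimension $p-1$. Every component of $V(F,G)$ has dimension at least $p$, so if it meets $t=0$ it contains $L$. Let $O$ be the local ring of $\ba^{p+2}$ at the generic point of $L$. It has regular parameters $t,y,c_0$, and \eqref{pure} gives
\[
\length O/(F,G,t)=\rho NM=p\nu .
\]
The ring $O/(F,G)$ is Cohen-Macaulay of dimension one. By the associativity formula, this length is also $\sum_Ym_Y\length O/(I(Y),t)$, where $Y$ runs over the components containing $L$ and $m_Y$ is the multiplicity of $Y$. On the normalization of $W$ we have $t=s^p$, and the divisor $s=0$ maps isomorphically onto $L$. Hence $\length O/(I(W),t)=p$. So $W$ alone contributes $p\nu$, and there is no other $Y$.
\end{proof}

\section{On the elimination of a variable}\label{elimination}

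Set $B=A[s]$ and let $\pi:\ba^n\times\ba^1\to\ba^n$ be the projection. Let $\fa$ be an ideal of $B$ containing a polynomial that is monic in $s$. A \emph{double point} of $\fa$ is a triple $(x,\sigma,\sigma')\in\ba^{n+2}$ such that $(s-\sigma)(s-\sigma')$ divides $u(x,s)$ for all $u\in\fa$. We allow $\sigma=\sigma'$, and we call $(x,\sigma)$ the \emph{source} of the double point.

Let $\fc$ be the ideal of $B$ generated by $\fa$ and the annihilator of the finite $A$-module $B/(A+\fa)$. Then $\fc\subseteq A+\fa$. By Nakayama's Lemma, $x$ lies in the support of this module if and only if the fibre of $B/\fa$ over $x$ has length at least two. Hence $V(\fc)$ is the set of sources of double points.

\begin{lemma}\label{replace}
Let $Z'\subset\ba^{n+1}$ be a variety of codimension $m\geq3$ with $s\notin I(Z')$, and let $\underline{u}$ be a primitive system for $Z'$. Let $0\leq j\leq m-2$; if $j\geq1$, assume that $\partial u_1/\partial s\notin I(Z')$. Suppose that $\fa=(u_1,\ldots,u_{m-1})$ contains a monic polynomial in $s$, and that in a neighbourhood of $Z'$ all sources of double points of $\fa$ lie in $Z'\cap V(s)$.

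Then there is an $L$ such that, for every $\psi\in s^LB$, the variety $Z'$ has a primitive system beginning with $u_1,\ldots,u_j,c-\psi$, for some $c\in A$.
\end{lemma}
\begin{proof}
Set $J=J(\underline{u})$. By the Nullstellensatz, for some $L\geq1$ we have $(s,u_m)^L\subseteq\fc$ locally at every point of $Z'$. Hence $(s,u_m)^L\subseteq\fc+J^{L+1}$, and there is a $c\in A$ with
\[
c-\psi\equiv u_m^L\pmod{\fa+J^{L+1}}.
\]
Locally along $Z'$ we have $J=\fa+(u_m)$, and so $\fa+(c-\psi)=\fa+(u_m^L)$. Thus the sequence $u_1,\ldots,u_j,c-\psi,u_{j+1},\ldots,u_{m-1}$ isolates $Z'$. This remains true if an element of $A\cap\fa$ is added to $c$.

A general point of $Z'$ lies outside $V(\fc)$. Over a neighbourhood of its image, $\pi$ therefore embeds $\Spec B/\fa$ in $\ba^n$. This scheme is smooth of dimension $n-m+2$ at that point. So the gradients of the elements of $A\cap\fa$ span a space of dimension $m-2$, and their $s$-components are zero. In the span of $\nabla u_1,\ldots,\nabla u_j$, the vectors with zero $s$-component form a space of dimension $\max(j-1,0)<m-2$. Hence some $h\in A\cap\fa$ has its gradient outside this span. Replacing $c$ by $c+h$ if necessary, so does $c-\psi$. Now apply Lemma~\ref{basic}$(b)$.
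\end{proof}

\begin{proposition}\label{eliminate}
Let $Z'\subset\ba^{n+1}$ be a variety of codimension $m\geq3$ with $s\notin I(Z')$. Suppose that it has a primitive system with
\[
u_1=\tau-s^p,\qquad u_2=\eta-s^q,
\]
where $\tau,\eta\in A$, $p\geq2$, $q=2ap+1$ and $a\geq1$. Then $Z=\pi(Z')\subset\ba^n$ has a primitive system.
\end{proposition}
\begin{proof}
We first arrange that $u_3,\ldots,u_{m-1}\in A$. Suppose that $u_3,\ldots,u_j\in A$, where $2\leq j\leq m-2$. Consider the sequence
\[
u_1,\ldots,u_{m-2},\quad u_m^2-su_{m-1},\quad u_{m-1}.
\]
It has the same zeros as $\underline{u}$. It is primitive, because $\nabla(u_m^2-su_{m-1})=-s\nabla u_{m-1}$. Let $(x,\sigma,\sigma')$ be a double point of the ideal of its first $m-1$ terms. Then $\sigma^p=\sigma'^p$ and $\sigma^q=\sigma'^q$, so $\sigma=\sigma'$. This is a double root of $s^p-\tau(x)$, so $\sigma=0$. Now $s^2$ divides $u_m(x,s)^2-su_{m-1}(x,s)$, which forces $u_m(x,0)=0$ and then $u_{m-1}(x,0)=0$. So the source lies in $V(\underline{u},s)$. Lemma~\ref{replace}, with $\psi=0$, gives a primitive system with the same first $j$ terms and with the next term in $A$.

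Assume then that $u_3,\ldots,u_{m-1}\in A$. Write $u_m\equiv\sum_{i<p}h_is^i$ modulo $u_1$, with $h_i\in A$, and let
\[
\phi=(\tau,\eta,h_0,\ldots,h_{p-1}):\ba^n\to\ba^{p+2}.
\]
The map $\pi$ is finite and injective on $V(u_1,u_2)$. Hence $Z$ is a connected component of
\[
\pi(V(\underline{u}))=V(u_3,\ldots,u_{m-1})\cap\phi^{-1}(W).
\]
By Theorem~\ref{universal}, the $m-1$ polynomials $u_3,\ldots,u_{m-1},\phi^*F,\phi^*G$ isolate $Z$.

The open set $\tau\neq0$ meets $Z$, and over it $\pi$ identifies the scheme $V(u_1,u_2)$ with the scheme $V(\phi^*\Pi)$. So $V(u_3,\ldots,u_{m-1},\phi^*\Pi)$ is smooth of codimension $m-2$ at a general point of $Z$, and these $m-2$ functions have independent gradients. Since $\nabla\phi^*F$ is a non-zero multiple of $\nabla\phi^*\Pi$, our system is primitive.
\end{proof}

When the codimension is large, the two special equations can always be created.

\begin{proposition}\label{destabilize}
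Let $Z\subset\ba^n$ be a variety of dimension $d$, with $n\geq2d+2$. If $Z'=Z\times0\subset\ba^{n+1}$ has a primitive system, then so has $Z\subset\ba^n$.
\end{proposition}
\begin{proof}
Let $z$ be the last coordinate and $u_1,\ldots,u_m$ the given system, so $m=n+1-d\geq3$. Since $\nabla u_1\neq0$, after a shear $x_i\mapsto x_i+\lambda_iz$ we may assume that $\xi=(\partial u_1/\partial z)|_{z=0}\in A$ does not lie in $I(Z)$. Take $s=z+\xi$ as the last coordinate. Then $s\notin I(Z')$, and $\partial u_1/\partial s=s$ on $Z'$.

We carry out the following step twice, first with $j=0$ and then with $j=1$. In the second round $u_1$ will be $\tau-s^p$. So in both rounds, the zeros of $\partial u_1/\partial s$ on $Z'$ are those of $s$.

Let $h_1,\ldots,h_l$ generate $J(\underline{u})^2$, and let $H$ be the $k$-span of the $h_i$ and the $sh_i$. If $j=0$, add to $u_1$ a power of $s-\xi$ that lies in $J(\underline{u})^2$ and whose degree in $s$ exceeds those of $u_1$ and of all elements of $H$. Now add a general element of $H$ to each of $u_{j+1},\ldots,u_{m-1}$. By Lemma~\ref{basic}$(a)$ the system stays primitive, and $\fa=(u_1,\ldots,u_{m-1})$ contains a monic polynomial. Its double points lie in a fixed set $\Delta_j$, where $\Delta_0=\ba^{n+2}$ and $\Delta_1$ is the set of double points of $(\tau-s^p)$, which is finite over $\ba^n$. There are three kinds of triples $(x,\sigma,\sigma')\in\Delta_j$.

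Suppose that neither $(x,\sigma)$ nor $(x,\sigma')$ lies on $Z'$. Some linear combination of the $h_i$ is non-zero at both points, so $H$ maps onto $k[s]/((s-\sigma)(s-\sigma'))$. For the triple to be a double point therefore imposes $2(m-1-j)$ independent affine conditions on our choice. We have
\[
2(m-1-j)=2(n-d-j)\geq n+2-2j\geq\dim\Delta_j .
\]
So for a general choice there are only finitely many double points of this kind. Their sources form a closed set disjoint from $Z'$.

Suppose that exactly one of the two points lies on $Z'$. Such triples form a set of dimension at most $d+1-j$. Vanishing at the other point imposes $m-1-j\geq d+2-j$ conditions. So for a general choice there are no double points of this kind.

Suppose that both points lie on $Z'$. Then $\sigma=\sigma'$. At such a double point $\partial u_1/\partial s$ vanishes, and so the source lies in $Z'\cap V(s)$.

Thus Lemma~\ref{replace} applies. For $j=0$ we take $\psi=s^p$ with $p$ large, and obtain $u_1=\tau-s^p$. For $j=1$ we take $\psi=s^q$ with $q=2ap+1$ large, and obtain $u_2=\eta-s^q$. Proposition~\ref{eliminate} completes the proof.
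\end{proof}

\section{Some primitive surfaces}\label{surfaces}

The equation in the next lemma is the classical one for rational normal curves and their relatives (cf.\ \cite{rv2}, \cite{tho}, \cite{sah}). We only have to check that primitivity can be preserved.

\begin{lemma}\label{vertex}
Let $R$ be the coordinate ring of a primitive surface and $\xi$ an element of its fraction field. Suppose that, for some $0\neq g\in R$ and $N\geq1$, we have $g\xi^i\in R$ for $0\leq i\leq N$, and that $V(g,g\xi^N)$ is finite. Then $R[\xi]$ is primitive.
\end{lemma}
\begin{proof}
Set $G=g(y-\xi)^N\in R[y]$. Since $(g\xi^i)^N=g^{N-i}(g\xi^N)^i$, the function $G$ equals $\pm g\xi^N$ wherever $g=0$. So $V(G,g)$ has dimension at most one. As $V(G)$ has pure dimension two, it is the closure of the graph of $\xi$, namely $\Spec R[\xi]$.

Let $u_1,\ldots,u_m$ be a primitive system for $Z=\Spec R$, and lift $G$ to a polynomial. The gradients of the elements of $I(Z)$ span a space of dimension $m$. So the lift can be chosen with $\nabla G$ outside the span of $\nabla u_1,\ldots,\nabla u_{m-1}$. Then $u_1,\ldots,u_{m-1},G,u_m$ is a primitive system.
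\end{proof}

Let $S$ be a finitely generated monoid with group $\bz^2$, whose cone contains no line. For each of the two edges of the cone, the elements of $S$ on that edge generate a cyclic group. Let $b_1$ and $b_2$ be the generators of these groups that lie in the cone. Let $S^+$ be the monoid formed by $\bn b_1$, $\bn b_2$ and all the lattice points interior to the cone.

\begin{proposition}\label{toric}
With these notations:
\begin{itemize}
\item[$(a)$] $\Spec k[S^+]\to\Spec k[S]$ is finite and bijective;
\item[$(b)$] $k[S^+]$ is primitive.
\end{itemize}
\end{proposition}
\begin{proof}
The ring $k[S^+]$ lies between $k[S]$ and its normalization, so it is finite over $k[S]$. All sufficiently large multiples of any $c\in S^+$ lie in $S$. On an edge this is the basic property of numerical semigroups. In the interior it holds because $S$ contains a translate of the set of lattice points of the cone. The value of $t^c$ at a point is determined by those of two consecutive powers, and $(a)$ follows.

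Choose indivisible interior lattice vectors $v_1,\ldots,v_l$, $l\geq2$, ordered from $b_1$ to $b_2$, that together with $b_1$ and $b_2$ generate $S^+$. Inserting more vectors, we may assume that $b_1+b_2$ is a multiple of one of them, and that each pair $v_i,v_{i+1}$ is a basis of $\bz^2$. Consider the chain
\[
\langle v_1,v_2\rangle\subset\langle v_1,v_2,v_3\rangle\subset\cdots\subset\langle v_1,\ldots,v_l\rangle\subset\langle v_1,\ldots,v_l,b_2\rangle\subset S^+ .
\]
The first monoid ring is a polynomial ring, hence primitive.

Let $S'$ be a member of the chain other than the last. We claim that if $c$ is a lattice point interior to the cone of $S'$, and $0\neq e\in S'$ lies on an edge of that cone, then $c+Le\in S'$ for $L\gg0$. If $e$ is a multiple of some $v_i$, write $c$ in the basis formed by $v_i$ and its neighbour in $S'$; the coefficient of the neighbour is positive. If $e$ is a multiple of $b_2$, use that $c\in S^+=\bn b_1+S'$ and that $b_1+b_2\in S'$.

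Let $v$ be the next generator in the chain. There are non-zero $e,e'\in S'$, one on each edge of its cone, and $N_0\geq1$ with $e+N_0v=e'$. For $0\leq i<N_0$, the point $e+iv$ is either $e$ or interior. By the claim, we can choose $L$ such that $e+iv+Le$ and $e+iv+Le'$ lie in $S'$ for all these $i$. Set $K=2L+1$. For $0\leq j<K$ and $0\leq i<N_0$,
\[
Ke+(jN_0+i)v=(K-1-j)e+je'+(e+iv)\in S',
\]
because one of $K-1-j$ and $j$ is at least $L$. Also $Ke+KN_0v=Ke'$, and $t^e$ and $t^{e'}$ vanish together only at the origin. So Lemma~\ref{vertex} applies to $R=k[S']$, $\xi=t^v$, $g=t^{Ke}$ and $N=KN_0$. Part $(b)$ follows by induction along the chain.
\end{proof}

\begin{proposition}\label{genus}
Let $C$ be a smooth projective curve of genus $g\leq1$ and $\mathcal{L}$ a line bundle of degree at least $2g+1$. Then $\bigoplus_{j\geq0}H^0(C,\mathcal{L}^j)$ is primitive.
\end{proposition}
\begin{proof}
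The bundle $\mathcal{L}$ corresponds to a multiple of a point $P$. For $e\geq2g+1$, set $R_e=\bigoplus_jH^0(C,jeP)T^j\subset k(C)[T]$. These rings are generated in degree one. The ring $R_{2g+1}$ is a polynomial ring or the ring of a plane cubic, so it is primitive.

Let $f$ have a pole of order $e+1$ at $P$ and no other pole. Then $R_{e+1}=R_e[fT]$. For $0\leq i\leq e$ we have $i(e+1)\leq(i+1)e$, so $T(fT)^i\in R_e$. The section $T$ vanishes only at $P$, where $T(fT)^e$ does not vanish. So Lemma~\ref{vertex} carries primitivity from $R_e$ to $R_{e+1}$.
\end{proof}

\section{Main Theorem}\label{mt}

We can now put the pieces together. Recall that $k$ is algebraically closed of characteristic zero.

\begin{theorem}\label{general}
Let $Z'\to Z$ be a finite bijective morphism of affine varieties of dimension $d$, with $Z'$ primitive. Then:
\begin{itemize}
\item[$(a)$] $Z$ is primitive;
\item[$(b)$] for every embedding $Z\subset\ba^n$ with $n\geq2d+2$, we have $\ara(I(Z))=n-d$.
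\end{itemize}
\end{theorem}
\begin{proof}
Over each subvariety of $Z$ lies a single subvariety of $Z'$. It maps bijectively, and so birationally, since the characteristic is zero. Thus $k[Z]\subseteq k[Z']$ is a finite extension that is bijective on primes and trivial on residue fields. By Swan \cite[\S2]{swan}, such an extension is a finite composite of extensions $R\subset R[s]$ with $s^2,s^3\in R$. So for $(a)$ we may assume that $k[Z]=R$ and $k[Z']=R[s]$, with $s\notin R$.

By Lemma~\ref{basic}$(c)$, $Z'$ has a primitive system in an embedding whose coordinates are $s$ and a list of generators of $R$, possibly including zeros. Adjoin two more coordinates $\tau=s^2$ and $\eta=s^5$, and put $\tau-s^2$ and $\eta-s^5$ in front of the system. The coordinates other than $s$ still generate $R$. Hence Proposition~\ref{eliminate}, with $p=2$ and $a=1$, proves $(a)$.

By $(a)$ and Lemma~\ref{basic}$(c)$, some $Z\times0\subset\ba^{n+N}$ has a primitive system. Applying Proposition~\ref{destabilize} $N$ times gives one for $Z\subset\ba^n$. Now use Lemma~\ref{basic}$(d)$.
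\end{proof}

\begin{theorem}\label{main}
Let $n\geq6$, and let $I\subset k[x_1,\ldots,x_n]$ be one of the following:
\begin{itemize}
\item[$(a)$] the ideal $\fp_{\underline{a}}$ of a toric surface, for instance that of a monomial curve in $\bp^{n-1}$;
\item[$(b)$] the ideal of an irreducible curve $C\subset\bp^{n-1}$ of geometric genus at most one, all of whose points are unibranch.
\end{itemize}
Then $I$ is the radical of an ideal generated by $n-2$ polynomials.
\end{theorem}
\begin{proof}
Let $S$ be the monoid generated by $\underline{a}$; we may assume that its group is $\bz^2$. If its cone contains no line, $(a)$ follows from Proposition~\ref{toric} and Theorem~\ref{general}. If the cone is the whole plane, $k[S]$ is a Laurent ring, hence primitive by Lemma~\ref{basic}$(c)$. If it is a half-plane, let $e$ generate the group of units of $S$, and let $S_0$ be generated by $e$ and the non-units among the $a_i$. Then the cone of $S_0$ contains no line, and $k[S]=k[S_0]_{t^e}$. So $k[S]$ is primitive by Proposition~\ref{toric}, Theorem~\ref{general}$(a)$ and Lemma~\ref{basic}$(c)$. In both cases Theorem~\ref{general}$(b)$ applies with $Z'=Z$.

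In $(b)$, the normalization $\widetilde{C}\to C$ is bijective. Let $\mathcal{L}$ be the pull-back of $\mathcal{O}(1)$. Since it defines a birational map, its degree is at least three when the genus is one. The morphism $\Spec\bigoplus_jH^0(\widetilde{C},\mathcal{L}^j)\to\Spec A/I$ is finite and bijective. Apply Proposition~\ref{genus} and Theorem~\ref{general}.
\end{proof}

\begin{example}
For $\delta\geq6$, the monomial curve in $\bp^5$ with exponents $0,1,2,\delta-2,\delta-1,\delta$ is smooth but not linearly normal. So its coordinate ring is not Cohen-Macaulay. By \cite{bmt2}, its ideal is not the radical of four binomials. By Theorem~\ref{main}, it is the radical of four polynomials.
\end{example}

\begin{example}
Let $S$ be a submonoid of $\bn^d$ with finite complement. Then $\ba^d\to\Spec k[S]$ is finite and bijective. By Theorem~\ref{general}, the toric ideal of any list of $n\geq2d+2$ generators of $S$ has arithmetic rank $n-d$. If $S\neq\bn^d$, the ring $k[S]$ has depth one at the origin, whatever $d$ is.
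\end{example}

\begin{remark}
The bound $n\geq2d+2$ is used only in Proposition~\ref{destabilize} and Lemma~\ref{basic}$(d)$, and can always be met by adding coordinates that vanish on the variety. Hence, with no restriction on the codimension, the coordinate ring of a toric surface, or of the cone over a curve as in Theorem~\ref{main}$(b)$, is a complete intersection modulo its nilradical.
\end{remark}

{\small
\begin{thebibliography}{BMT2}
\bibitem[BF]{bf} C. B\u{a}nic\u{a}, O. Forster, Multiplicity structures on space curves, Contemp. Math. {\bf 58} (1986), 47--64.
\bibitem[BMT1]{bmt1} M. Barile, M. Morales, A. Thoma, On simplicial toric varieties which are set-theoretic complete intersections, J. Algebra {\bf 226} (2000), 880--892.
\bibitem[BMT2]{bmt2} M. Barile, M. Morales, A. Thoma, Set-theoretic complete intersections on binomials, Proc. Amer. Math. Soc. {\bf 130} (2002), 1893--1903.
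\bibitem[CN]{cn} R.C. Cowsik, M.V. Nori, Affine curves in characteristic $p$ are set theoretic complete intersections, Invent. Math. {\bf 45} (1978), 111--114.
\bibitem[DC]{dc} C. D'Cruz, Symbolic powers, set-theoretic complete intersection and certain invariants, arXiv:2003.09101.
\bibitem[ES]{es} D. Eisenbud, B. Sturmfels, Binomial ideals, Duke Math. J. {\bf 84} (1996), 1--45.
\bibitem[Fer]{fer} D. Ferrand, Set-theoretical complete intersections in characteristic $p>0$, Lecture Notes in Math. {\bf 732}, Springer, 1979, 82--89.
\bibitem[Har]{har} R. Hartshorne, Complete intersections in characteristic $p>0$, Amer. J. Math. {\bf 101} (1979), 380--383.
\bibitem[Moh]{moh} T.T. Moh, Set-theoretic complete intersections, Proc. Amer. Math. Soc. {\bf 94} (1985), 217--220.
\bibitem[MK]{mk} N. Mohan Kumar, On two conjectures about polynomial rings, Invent. Math. {\bf 46} (1978), 225--236.
\bibitem[OP]{op} L. O'Carroll, F. Planas-Vilanova, The primary components of positive critical binomial ideals, J. Algebra {\bf 373} (2013), 392--413.
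\bibitem[RV1]{rv1} L. Robbiano, G. Valla, Some curves in $\bp^3$ are set-theoretic complete intersections, Lecture Notes in Math. {\bf 997}, Springer, 1983, 391--399.
\bibitem[RV2]{rv2} L. Robbiano, G. Valla, On set-theoretic complete intersections in the projective space, Rend. Sem. Mat. Fis. Milano {\bf 53} (1983), 333--346.
\bibitem[\c{S}ah]{sah} M. \c{S}ahin, Producing set-theoretic complete intersection monomial curves in $\bp^n$, arXiv:math/0610316.
\bibitem[Swa]{swan} R.G. Swan, On seminormality, J. Algebra {\bf 67} (1980), 210--229.
\bibitem[Tho]{tho} A. Thoma, On the set-theoretic complete intersection problem for monomial curves in $\ba^n$ and $\bp^n$, J. Pure Appl. Algebra {\bf 104} (1995), 333--344.
\bibitem[WZ]{wz} U. Walther, W. Zhang, Local cohomology -- an invitation, arXiv:2106.09796.
\end{thebibliography}}

\end{document}
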